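\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[scale=0.75]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\D}{\mathbb D}
\newcommand{\cX}{\mathscr X}\newcommand{\cY}{\mathscr Y}\newcommand{\cL}{\mathscr L}
\newcommand{\cF}{\mathcal F}\newcommand{\tX}{\mathbf X}
\newcommand{\bc}{\mathbf c}\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}{\mathrm{an}}\newcommand{\CY}{\mathrm{CY}}
\newcommand{\NAMA}{\mathrm{MA_{NA}}}\newcommand{\PMA}{\mathrm{MA_{poly}}}
\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\Aff}{Aff}
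\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\trop}{trop}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Non-archimedean Calabi--Yau metrics on K3 surfaces are toric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the non-archimedean Calabi--Yau metric of any maximally degenerate family of polarized K3 surfaces is, after a finite base change, the restriction of a toric metric under a projective embedding. It follows that the polyhedral Monge--Amp\`ere equation for the Calabi--Yau measure has a solution on every sufficiently fine tropicalization. We also prove Li's comparison property for all these families, in its original form. The solution is explicit: on the essential skeleton it is given by the periods of an elliptic K3 surface determined by the monodromy and the polarization.
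\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-archimedean pluripotential theory attaches a canonical metric to a degeneration of polarized Calabi--Yau manifolds. Let $(X,L)$ be such a family, of relative dimension $d$, projective over the punctured disc $\D^*$ and meromorphic at the origin. We view it as a variety over $K=\C((t))$. Let $\mu_0$ be the Lebesgue measure of mass $(L^d)$ on the essential skeleton $\Sk(X)\subset X^{\an}$. By Boucksom, Favre and Jonsson \cite{BFJ}, the equation
\[
\NAMA(\Psi_{\CY})=\mu_0
\]
has a continuous semipositive solution on $L^{\an}$, unique up to a constant. This metric is the limit of the Ricci-flat potentials of the fibers \cite{Li25}, and it controls the metric SYZ conjecture \cite{Li23,Li26}. It is produced by a variational argument on $X^{\an}$, which is an inverse limit of infinitely many tropicalizations, and nothing in that argument says that one tropicalization is enough to describe it.

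The goal of this paper is to show that one is enough for every maximally degenerate family of K3 surfaces, and to compute the metric. We call $(X,L)$ a \emph{Type III degeneration} if the fibers are K3 surfaces and $\dim\Sk(X)=2$.

\subsection{Toric metrics and the polyhedral Monge--Amp\`ere equation}
Botero, Mazzon and Pille-Schneider \cite{BMP} define a Monge--Amp\`ere operator $\PMA$ on balanced polyhedral spaces, and propose to construct $\Psi_{\CY}$ by solving the corresponding equation on a tropicalization of $X$. They prove an existence theorem in dimension one and apply the method to an elliptic curve. Amini, Piquerez and Wu \cite{APW} show that a solution on a strongly faithful tropicalization always recovers $\Psi_{\CY}$. They also show that, on most tropical varieties of dimension at least two, some measures admit no solution. What remains is the question whether the Calabi--Yau measure admits one on a suitable tropicalization.

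Positive answers are known for special hypersurfaces and complete intersections in toric varieties, by optimal transport \cite{HJMM,Li24,AH,GY}. In those cases $\Psi_{\CY}$ comes from a toric metric on the ambient space. Andreasson and Hultgren \cite{AH} found, however, that the transport problem often has no solution. Our first result shows that for K3 surfaces a change of embedding always removes the obstruction.

We write metrics additively, so that a section $s$ defines a singular metric $\log|s|$. Let $\mathcal C$ be the class of convex functions $F(y_0,\dots,y_N)$, in any number of variables, such that $F-\max_iy_i$ is bounded. These correspond to the semipositive toric metrics on $(\PP^N,\mathcal O(1))$.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:toric}
Let $(X,L)$ be a Type III degeneration. After a finite base change, there exist sections $s_0,\dots,s_N$ of a multiple $mL$, defining a closed embedding, and a function $F\in\mathcal C$ such that
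\[
m\Psi_{\CY}=F(\log|s_0|,\dots,\log|s_N|)\qquad\text{on all of }X^{\an}.
\]
\end{theorem}

No assumption is made on the degree, on the Picard lattice, or on the existence of a toric degeneration.

\begin{theorem}[Theorem \ref{thm:poly}]
Let $\tX$ be the tropicalization of $X$ defined by any finite family of nonzero sections of $mL$ containing $s_0,\dots,s_N$, and let $\gamma$ be the reference function induced by $\mathcal O(1)$. Then the equation $\PMA(\Phi)=m^2\trop_*\mu_0$ has a solution $\Phi\in\mathrm{PC}^{\mathrm{reg}}(\tX,\gamma)$, and $\Phi$ pulls back to $m\Psi_{\CY}$.
\end{theorem}

\subsection{The comparison property}
The application aimed at in \cite{BMP} is Li's \emph{comparison property} \cite{Li23}. It asks for an snc model $(\cX,\cL)$, with model metric $\Psi_{\cL}$, such that the function $\Psi_{\CY}-\Psi_{\cL}$ is invariant under the retraction $\rho_{\cX}$ over the whole interior of each maximal face of the skeleton. Besides the examples above, it is known for abelian varieties and related quotients \cite{Liu,GO}.

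Using the bases constructed by Blum and Liu \cite{BL}, Li \cite{Li26} recently proved a weak form in all dimensions: invariance holds over some open subset of full measure. This suffices for the metric SYZ conjecture, but gives no description of the exceptional set. The original property is a finiteness statement, since it confines that set to finitely many rational walls.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:comp}
After a finite base change, every Type III degeneration satisfies the comparison property. It holds for a Kulikov model $\cX$, and over the maximal faces of $\Sk(X)$ for every snc model dominating $\cX$.
\end{theorem}

Together with the abelian case, this settles the comparison property in dimension two.

\subsection{An explicit solution}
Assume the monodromy is unipotent. It determines an isotropic class $\delta\in H^2(X_t,\Z)$ and a class $\lambda\in M=\delta^\perp/\delta$. Let $\ell\in M$ be the class of $L$, and put $\kappa=(\lambda^2/\ell^2)^{1/2}$. There is an elliptic K3 surface $S\to\PP^1$ whose holomorphic form has class $\lambda+i\kappa\ell$. Integrating this form along a basis of cycles of the fibers gives local $1$-forms $du$ and $\tau\,du$ on $\PP^1$.

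\begin{theorem}[Theorem \ref{thm:main}]\label{intro:explicit}
For the model $(\cX,\cL)$ of Theorem \ref{intro:comp}, there is a homeomorphism $\Sk(X)\simeq\PP^1$ with the following property. On each open triangle, suitable primitives $x=\Re\int du$ and $y=-\Re\int\tau\,du$ are integral affine coordinates, and
\[
\kappa\, d(\Psi_{\CY}-\Psi_{\cL})=\Big(\Im\int\tau\,du\Big)dx+\Big(\Im\int du\Big)dy .
\]
\end{theorem}

For the quartic family $z_0z_1z_2z_3+tP=0$ one finds $du=C\eta(\tau)^6d\tau$; see Section \ref{sec:example}. This is a closed formula for the solution constructed in \cite{HJMM} and studied in \cite{JMPS}.

The Monge--Amp\`ere structure on the base of $S$ is not new. It is the Gromov--Hausdorff limit found by Gross and Wilson \cite{GW} and, in general, by Odaka and Oshima \cite{OO}. Our task is to place it inside $X^{\an}$ and to extend it to a metric there. The main new step is Theorem \ref{thm:finite}: the potential, although transcendental, is a convex function of \emph{finitely many} rational piecewise affine potentials. Each of these defines a nef line bundle on a Kulikov model, once the singular points have been slid to suitable positions. Different potentials need different models, but all the models agree near the triple points.

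Sliding singular points goes back to Kontsevich and Soibelman \cite{KS}. The method of building a Kulikov model from an affine sphere and recognizing it by the Torelli theorem is taken from work of Alexeev, Engel, Friedman and Thompson \cite{EF,AET,AE}.

\subsection{Future research directions}
We do not know whether Theorems \ref{intro:toric} and \ref{intro:comp} hold in dimension three or more. Our proof relies on the Torelli theorem and on precise asymptotics at the singular points, such as the bound on $\Re\tau$ in Section \ref{sec:Instar}. Hyperk\"ahler manifolds have analogues of both and are the natural next case. It would also be useful to bound $m$ and $N$ in terms of $\lambda^2$ and $\ell^2$.

\section{Preliminaries on affine spheres and Kulikov models}

\subsection{Affine spheres}
The \emph{kink} of a piecewise affine function $f$ along a line $\R v$, with $v\in\Z^2$ primitive, is the number $k$ such that $f-k\max(0,\det(v,\cdot))$ is locally affine.

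\begin{defi}[Local models]\label{def:local}
Let $\bv=(v_1,\dots,v_e)$ and $\bc=(c_1,\dots,c_e)\in\R^e$ be of one of two kinds:
\begin{itemize}
\item \emph{multiplicative}: every $v_i$ equals $(0,-1)$;
\item \emph{additive of type $(p,q,r)$}: $\bv$ consists of $p$ copies of $(1,0)$, $q$ copies of $(0,1)$ and $r$ copies of $(-1,-1)$, and every $c_i$ is nonnegative.
\end{itemize}
The points $c_iv_i$ are the \emph{nodes} and the half-lines $(c_i,\infty)v_i$ are the \emph{cuts}. We write $\R^2(\bv,\bc)$ for the plane with the following affine structure off the nodes. A continuous function $f$ is affine if it is affine in the usual sense off the cuts, and has kink $k\,\partial_{v_i}f$ at a point lying on exactly $k$ cuts of direction $v_i$.
\end{defi}

Changing $\bc$ from $0$ to another value changes the affine structure only along the segments $[0,c_iv_i]$.

\begin{defi}[Affine spheres and potentials]
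An \emph{affine sphere} is a $2$-sphere $B$ with a finite subset $\Sigma$ and an atlas on $B\setminus\Sigma$ with transition maps in $\mathrm{SL}_2(\Z)\ltimes\R^2$, such that the germ at each point of $\Sigma$ is the germ of some $\R^2(\bv,0)$ at the origin. Let $\Aff$ be the sheaf of continuous functions on $B$ that are affine off $\Sigma$. A \emph{potential} is a global section of $\mathcal C^0/\Aff$.
\end{defi}

Let $\Lambda$ be the local system of integral tangent vectors on $B\setminus\Sigma$, identified with its dual by the area form. The translation parts of the transition maps define the \emph{radiance class} $\rad(B)\in H^1(B\setminus\Sigma,\Lambda_\R)$.

A potential $\phi$ has a class $[\phi]\in H^1(B,\Aff)$, and two potentials have the same class exactly when they differ by a continuous function. The quotient $\Aff/\R$ is the direct image of $\Lambda_\R$, and $H^1(B,\R)=0$. Hence $H^1(B,\Aff)$ injects into $H^1(B\setminus\Sigma,\Lambda_\R)$, and we regard $[\phi]$ as an element of the latter group.

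Let $B^\circ$ be the complement of small open discs around $\Sigma$. We denote by $M(B)$ the image of $H^1(B^\circ,\partial B^\circ;\Lambda)$ in $H^1(B\setminus\Sigma,\Lambda_\R)$. By Poincar\'e duality the cup product is nondegenerate on $M(B)$.

\begin{lemma}\label{lem:bundle}
Let $Y$ be a K3 surface, and let $Y^\circ\subset Y$ be a compact $4$-dimensional submanifold which is a torus bundle over $B^\circ$, with $R^1\Z=\Lambda$ and primitive fiber class $\delta$. Restriction defines a map $\res\colon\delta^\perp/\delta\to H^1(B^\circ,\Lambda_\R)$. It is an isomorphism onto $M(B)$, preserving the forms up to sign, in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item the bundle extends to a Lefschetz fibration $Y\to B$ with one nodal fiber over each disc;
\item $M(B)$ is unimodular of rank $20$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Leray spectral sequence gives $\res$, and gives $H^2(Y^\circ,\partial Y^\circ)/\Z\delta=H^1(B^\circ,\partial B^\circ;\Lambda)$. Extension by zero maps this group to $\delta^\perp/\delta$ and preserves the forms up to sign. Its composition with $\res$ is the natural map onto $M(B)$. As $\delta^\perp/\delta$ is unimodular of rank $20$, it suffices to show that extension by zero is onto.

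In case (i), a class of $H_2(Y)$ comes from $H_2(Y^\circ)$ exactly when it is orthogonal to the nodal fibers, that is, to $\delta$. In case (ii), the image modulo its radical is $M(B)$. So the image is unimodular of rank $20$, and is everything.
\end{proof}

\subsection{Kulikov models}\label{sec:kulikov}
We recall standard facts from \cite{FM,FS,AE}. A \emph{Kulikov model} is a proper family $\cX\to\D$ with K3 general fiber, smooth total space, trivial canonical bundle and reduced snc central fiber $X_0$. We only use Type III models. Their dual complex $B$ is a triangulated sphere, and the component $V_v$ at a vertex $v$ is a rational surface with an anticanonical cycle $\sum_jD_j$ of double curves.

Each triangle is declared to be a unimodular lattice triangle. If $e_j$ is the edge vector at $v$ corresponding to $D_j$, the affine structure extends across the edges by the rule
\[
e_{j-1}+e_{j+1}=-D_j^2\,e_j .
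\]
It extends over $v$ when $V_v$ is toric. If $V_v$ is obtained from a toric surface by blowing up smooth points of the boundary, on the divisors with rays $v_1,\dots,v_e$, the germ at $v$ is $\R^2(\bv,0)$. We call $\cX$ \emph{generic} if each nontoric component is obtained by a single such blowup, and these components are pairwise disjoint.

Suppose the general fiber $X$ is polarized. Then $\cX$ need not be projective, but it is dominated by projective models, and its completion along $X_0$ is a strictly semistable formal model of $X^{\an}$. We have $B=\Sk(X)$, and $\mu_0$ is a multiple of the area measure \cite{NX,BJ}. The preimage of an open triangle under $\rho_{\cX}\colon X^{\an}\to B$ is the set of points centered at the corresponding triple point. We will use two results.

\begin{theorem}[Shepherd-Barron \cite{SB}]\label{thm:SB}
A $\Q$-line bundle $\cL$ on a Kulikov model which is nef on $X_0$, and nef and big on the general fiber, is relatively semiample. In particular $\Psi_{\cL}=\frac1m\max_i\log|s_i|$ for finitely many sections $s_i$ of a multiple $m\cL$.
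\end{theorem}

\begin{theorem}[Vilsmeier \cite{Vil}]\label{thm:Vil}
Suppose a semipositive metric $\Psi$ equals $\Psi_{\cL}+f\circ\rho_{\cX}$ over an open triangle $T$, with $f$ smooth and convex. Then the restriction of $\NAMA(\Psi)$ to $\rho_{\cX}^{-1}(T)$ is the measure $2\det(D^2f)\,dx\,dy$ on $T$.
\end{theorem}

Let $\cL$ be a $\Q$-line bundle whose restriction to each $V_v$ is the class of a boundary divisor $\sum_ja_jD_j$. This is automatic for generic models, where the $D_j$ span $\operatorname{Pic}(V_v)_\Q$. Let $\psi_v$ be the function on the star of $v$, affine on triangles, with $\psi_v(v)=0$ and $\psi_v(v+e_j)=a_j$. Its kink along $e_j$ is $a_{j-1}+a_{j+1}+D_j^2a_j=\cL\cdot D_j$. Hence the $\psi_v$ define a potential $\psi_{\cL}$. If $f$ is affine on triangles and rational at the vertices, adding $\sum_vf(v)V_v$ to $\cL$ adds $f$ to $\psi_{\cL}$ and $f\circ\rho_{\cX}$ to $\Psi_{\cL}$.

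\begin{lemma}\label{lem:nef}
If all kinks of $\psi_{\cL}$ are nonnegative, and each vertex is a local minimum of some local representative of $\psi_{\cL}$, then $\cL$ is nef on $X_0$.
\end{lemma}

\begin{proof}
On $V_v$ the class of $\cL$ is an effective $\R$-divisor supported on the $D_j$, and it has nonnegative degree on each $D_j$.
\end{proof}

Finally we recall how flops move nodes. Suppose $v$ carries a single node, and the monodromy-invariant line through $v$ contains two edges $vw$ and $vw'$. Then $V_v$ has a ruling with one reducible fiber outside the boundary. Its components are $(-1)$-curves $E$ and $E'$, meeting the double curves of $vw$ and $vw'$ respectively. Flopping $E$ gives a new Kulikov model, in which $V_v$ is toric and $V_w$ is blown up once. The node has moved from $v$ to $w$. The flop is an isomorphism near every triple point.

\subsection{Monodromy and periods}
Consider a Type III degeneration with unipotent monodromy, or a Type III Kulikov model. The logarithm of the monodromy is, up to a sign convention,
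\begin{equation}\label{eq:PL}
\xi\longmapsto(\xi\cdot\lambda)\delta-(\xi\cdot\delta)\lambda ,
\end{equation}
with $\delta$ primitive isotropic and $\lambda\in M=\delta^\perp/\delta$ of positive square. The lattice $M$ is even and unimodular of signature $(2,18)$. Normalize the holomorphic form by $\Omega_t\cdot\delta=1$. The \emph{period map} $\D^*\to\Hom(M,\C^*)$ sends $t$ to $\xi\mapsto\exp(2\pi i\,\Omega_t\cdot\xi)$. It has the form $t^\lambda h(t)$, where $t^\lambda(\xi)=t^{\lambda\cdot\xi}$ and $h\colon\D\to\Hom(M,\C^*)$ is holomorphic. Changing the sign of $\delta$ changes that of $\lambda$.

For a Kulikov model, the following holds by \cite{FS}. The class $\delta$ is that of the vanishing torus at a triple point, and $\lambda^2$ is the number of triangles. The Clemens--Schmid sequence is exact, so an invariant class of type $(1,1)$ on all fibers comes from a $\Q$-line bundle on $\cX$. Moreover,
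\begin{equation}\label{eq:numcartier}
\lambda^\perp\simeq\widetilde\Lambda/\Xi ,
\end{equation}
where $\widetilde\Lambda\subset\bigoplus_v\operatorname{Pic}(V_v)$ consists of the classes whose degrees agree on the double curves, and $\Xi$ is spanned by the classes $\mathcal O(V_v)|_{X_0}$.

The next lemma is a form of the monodromy theorem of \cite{EF,AET}; compare also \cite{GS}. We include the proof because we need it together with line bundles.

\begin{lemma}\label{lem:monodromy}
Let $\cX$ be a generic Kulikov model with dual complex $B$, and assume that $M(B)$ is unimodular of rank $20$. There is an isomorphism $M\simeq M(B)$, preserving the forms up to sign and locally constant in families, which sends $\lambda$ to $\pm\rad(B)$ and $c_1(\cL|_{X_t})$ to $[\psi_{\cL}]$ for every $\cL$.
\end{lemma}

\begin{proof}
The real oriented blowup of $\cX$ along the components of $X_0$ is a fiber bundle over the real oriented blowup of $\D$. So we may replace $X_t$ by the fiber $Y_\theta$ over a boundary point $e^{i\theta}$. It is the union of the real oriented blowups $\widetilde V_v$ of the components along their double curves.

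If $V_v$ is toric, $\widetilde V_v$ is a principal $\Lambda\otimes U(1)$-bundle over the cell dual to $v$. Let $V_v$ and $V_w$ be toric and meet along $D$, with triple points $P$ and $P'$. Then $\widetilde V_v$ and $\widetilde V_w$ are glued by means of $\theta$ and of the trivialization of $N_{D/V_v}\otimes N_{D/V_w}\otimes\mathcal O(P+P')$ given by $t$. This trivialization is unique up to a scalar, and the torus acts with weight zero at $P$. So the gluing is equivariant. Increasing $\theta$ by $\theta'$ composes it with the action of $(w-v)\otimes e^{\pm i\theta'}$.

Take for $B^\circ$ the union of the cells dual to toric vertices. The union $Y^\circ$ of the corresponding $\widetilde V_v$ is a torus bundle over $B^\circ$ with fiber class $\pm\delta$, and Lemma \ref{lem:bundle}(ii) gives the isomorphism.

By the description of the gluing, the monodromy acts on $Y^\circ$ as translation by the section of $\Lambda_\R/\Lambda$ given in integral charts by $x\mapsto\pm x$. The class of this section in $H^1(B^\circ,\Lambda)$ is $\pm\rad(B)$. Translation by a section changes a cohomology class of degree one on the fibers by the class of that section. Comparing with \eqref{eq:PL} gives $\res\lambda=\pm\rad(B)$.

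Finally, replace $\cL$ by a multiple. A toric rational section of $\cL|_{V_v}$ with divisor $\sum a_jD_j$ trivializes the pullback of $\cL$ to $\widetilde V_v$. At a triple point, the ratio of two such sections is a unit times the monomial with exponent $\psi_v-\psi_w$. So the transition functions have winding vectors $d(\psi_v-\psi_w)$ on the fibers. Thus $\res c_1(\cL)=\pm[\psi_{\cL}]$ with a fixed sign, which we absorb into the isomorphism.
\end{proof}

\begin{prop}[Friedman--Scattone]\label{prop:periods}
Let $B$ be an affine sphere with a unimodular triangulation. Assume that its singular points are $24$ pairwise nonadjacent vertices, each a single node whose invariant line runs along edges, and that $M(B)$ is unimodular of rank $20$. Then $B$ is the dual complex of a generic Kulikov model, and every germ of the form $t^\lambda h(t)$ is the period map of such a model.
\end{prop}

\begin{proof}
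We recall how this follows from \cite{Fr,FS}; see also \cite[\S4]{AE}. Glue the toric surfaces, or their one-point blowups, prescribed by the vertices. The result has a period point in $\Hom(\widetilde\Lambda,\C^*)$, and it is $d$-semistable exactly when this point is trivial on $\Xi$. Changing the gluing along a double curve $D$ by $g\in\C^*$ multiplies the period point by $g^{\pm\deg_D}$. An element of $\widetilde\Lambda$ is determined by its degrees, since the boundary of each component spans its rational Picard group. So every point of $\Hom(\lambda^\perp,\C^*)$ is the period point of a $d$-semistable gluing, and this already holds in one connected family of gluings.

A $d$-semistable gluing has a semistable smoothing over a polydisc with coordinates $(z,w)\in\C\times\C^{19}$, with singular fibers over $z=0$. Its period map is $z^\lambda U(z,w)$ with $U$ holomorphic. The restriction of $U(0,w)$ to $\lambda^\perp$ is the period point of the singular fiber, and is a local isomorphism as a function of $w$. Hence $(\zeta,w)\mapsto\zeta^\lambda U(0,w)$, for $\zeta\in\C^*$, is a local isomorphism to $\Hom(M,\C^*)$, and for a suitable gluing it takes the value $h(0)$. The implicit function theorem solves $\zeta^\lambda U(t\zeta,w)=h(t)$. Pull the family back by $t\mapsto(t\zeta(t),w(t))$.
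\end{proof}

\section{The Monge--Amp\`ere potential of an elliptic K3 surface}

In this section and the next, $M$ is an even unimodular lattice of signature $(2,18)$, and $\lambda,\ell\in M$ are orthogonal classes of positive square. We attach to them an affine sphere with a convex potential, and describe its singular points.

\subsection{Construction}
Put $\kappa=(\lambda^2/\ell^2)^{1/2}$. By surjectivity of the period map there is a K3 surface $S$ with $H^2(S,\Z)=\mathrm{II}_{1,1}\oplus M$ and a holomorphic form $\Omega$ of class $\lambda+i\kappa\ell$. After reflections and a change of sign, a primitive isotropic vector $\delta_S\in\mathrm{II}_{1,1}$ is nef. It is then the fiber class of an elliptic fibration $\pi\colon S\to B=\PP^1$ with a section, and $\delta_S^\perp/\delta_S=M$. Let $\Sigma$ be the set of critical values.

Near a point of $B\setminus\Sigma$, integrate $\Omega$ along an oriented basis of cycles of the fibers. We obtain forms $du$ and $\tau\,du$, where $u$ is a holomorphic coordinate and $\Im\tau>0$. Choose $\cF(u)$ with $\cF''=\tau$, and set
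\begin{equation}\label{eq:coords}
u=x+is,\qquad H=\Im\cF,\qquad y=-H_s,\qquad \kappa\phi=H+sy .
\end{equation}
Then
\begin{equation}\label{eq:H}
H_{xx}=-H_{ss}=\Im\tau,\qquad H_{xs}=\Re\tau,\qquad \kappa\,d\phi=H_x\,dx+s\,dy .
\end{equation}
The vector $Z=(u,-\cF')$ is well defined up to $\mathrm{SL}_2(\Z)\ltimes\C^2$. We have $(x,y)=\Re Z$ and $\kappa\,d\phi=\det(\Im Z,d\Re Z)$. So the charts $(x,y)$ define an affine structure with $\Lambda=R^1\pi_*\Z$, and $\phi$ is defined up to affine functions. From \eqref{eq:H},
\begin{equation}\label{eq:MA}
\kappa\,D^2\phi=\Im\tau\,|du|^2,\qquad \det D^2\phi=\kappa^{-2}.
\end{equation}
In particular $\phi$ is strictly convex. The class of $dZ$ is the restriction of $\pm[\Omega]$. Therefore $\rad(B)$ and $[\phi]$ are the restrictions of $\pm\lambda$ and $\pm\ell$.

\subsection{Singular fibers}\label{sec:sing}
Near $b\in\Sigma$ we normalize $Z\to0$ at $b$. Then $\det(\Im Z,d\Re Z)$ is single valued. The local forms below show that it has a primitive $\kappa\phi_b$ tending to $0$ at $b$.

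\begin{lemma}\label{lem:kodaira}
Let $e$ be the Euler number of $\pi^{-1}(b)$. The germ of $B$ at $b$ is that of $\R^2(\bv,0)$, for a list $\bv$ of $e$ vectors. The list is multiplicative for a fiber of type $\mathrm I_n$, and otherwise it is additive of the following type:
\[
\begin{array}{c|c|c|c|c|c|c}
\mathrm{II}&\mathrm{III}&\mathrm{IV}&\mathrm I_n^*&\mathrm{IV}^*&\mathrm{III}^*&\mathrm{II}^*\\\hline
(1,1,0)&(2,1,0)&(3,1,0)&(n+2,2,2)&(3,3,2)&(4,3,2)&(5,3,2)
\end{array}
\]
Moreover $\phi_b>0$ on a punctured neighborhood of $b$.
\end{lemma}

The table agrees with Mandel's classification \cite{Man}. The proof sets up notation for Section \ref{sec:finite}.

\begin{proof}
In an additive model $\R^2(\bv,0)$, the developed images $w_0,w_1,\dots$ of the three rays satisfy
\begin{equation}\label{eq:develop}
w_{j-1}+w_{j+1}=(p_j-1)w_j,\qquad (p_0,p_1,p_2,p_3)=(p,q,r,p).
\end{equation}
The monodromy sends $(w_0,w_1)$ to $(w_3,w_4)$.

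\emph{Finite monodromy.} Let $z$ be a coordinate at $b$. The discriminant of the minimal Weierstrass equation vanishes to order $e$, and $\tau$ has a limit $\tau_0$ with $\Im\tau_0>0$. Hence $du\sim\text{const}\cdot z^{-e/12}dz$ and $Z=u\,(1,-\tau_0)+o(|u|)$. So $\Re Z$ defines a local diffeomorphism from a punctured disc to a punctured flat cone of angle $\vartheta=2\pi(1-e/12)$. It is proper near the vertex and has degree one, so it is an isomorphism of germs. For a suitable scale of the flat metric,
\begin{equation}\label{eq:quadratic}
\kappa\phi_b(a)=\tfrac12|a|^2+o(|a|^2),\qquad \kappa\nabla\phi_b(a)=a+o(|a|).
\end{equation}

An integral affine cone with finite monodromy is determined by its angle. Start \eqref{eq:develop} with $w_0=(1,0)$ and $w_1=(0,1)$. Type $(p,1,0)$ gives $w_3=(1,-1)$ and $w_4=(p,1-p)$, so the trace is $2-p$ and the angle lies in $(\pi,2\pi)$. Type $(p,3,2)$ gives $w_3=(-1,1)$ and $w_4=(2-p,p-3)$, so the trace is $p-4$ and the angle lies in $(0,\pi)$. Type $(2,2,2)$ gives $\R^2/\pm1$. For each entry of the table the angle is $\vartheta$.

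\emph{Type $\mathrm I_n$.} Take the vanishing cycle as the first cycle. Then $u$ is a coordinate centered at $b$, and $\tau-\frac n{2\pi i}\log u$ is holomorphic. Let $U$ be a small closed square centered at $0$ in the $u$-plane. Cut it along the negative imaginary axis, and take $\cF(0)=\cF'(0)=0$. Across the cut $\cF$ jumps by $nu^2/2$. So $y$ is continuous on $U$ and has kink $n$ along the cut. As $y$ is strictly increasing in $s$, the map $(x,y)$ identifies $U$ with a neighborhood of the origin in the multiplicative model.

On a vertical segment of $U$, the function $\kappa\phi_b-\sigma y$ has $s$-derivative $(s-\sigma)\Im\tau$. Hence, for every height $\sigma\ge0$ in $U$,
\begin{equation}\label{eq:vertical}
\kappa\phi_b-\sigma y\ \ge\ H(x,\sigma)\quad\text{on }U,\qquad\text{with equality exactly where }s=\sigma .
\end{equation}
The function $H(\cdot,0)$ is strictly convex, with minimum $0$ at $0$. So $\phi_b>0$ on $U\setminus\{b\}$.

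\emph{Type $\mathrm I_n^*$ with $n\ge1$.} Here $du$ is $z^{-1/2}dz$ times a unit. So $u$ is a coordinate on the double cover, the deck transformation is $\iota(u)=-u$, and $\tau-\frac n{\pi i}\log u$ is holomorphic and even. The previous case applies on the cover, with $2n$ in place of $n$. In particular \eqref{eq:vertical} holds there. The formula for $\tau$ gives
\begin{equation}\label{eq:iota}
y+y\circ\iota=n|x| .
\end{equation}
The quotient is therefore the half-plane $x\ge0$, with its boundary rays glued by $(x,y)\mapsto(-x,nx-y)$. This is the model of type $(n+2,2,2)$, since \eqref{eq:develop} with $w_0=(0,-1)$ and $w_1=(1,0)$ gives $w_3=(0,1)$ and $w_4=(-1,n)$.
\end{proof}

Thus $B$ is an affine sphere and $\phi$ is a potential on it.

\subsection{Sliding the nodes}
Choose disjoint small closed discs $D_b$ around the points of $\Sigma$, convex in the coordinates of the local models. A \emph{placement} $\bc$ is a choice, for each $b$, of parameters as in Definition \ref{def:local} with all nodes in the interior of $D_b$. Replacing $\R^2(\bv,0)$ by $\R^2(\bv,\bc)$ gives an affine sphere $B_{\bc}$ with the same underlying space. We regard $\phi$ as a potential on $B_{\bc}$ by using the representative $\phi_b$ on $D_b$.

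There are $24$ nodes in all. The placement is \emph{generic} if they are distinct and none lies at an additive point of $\Sigma$.

\begin{prop}\label{prop:lattice}
For a generic placement there is an isomorphism $M\simeq M(B_{\bc})$, preserving the forms up to sign, which sends $\lambda$ to $\pm\rad(B_{\bc})$ and $\ell$ to $[\phi]$.
\end{prop}

\begin{proof}
Over the interior of each $D_b$ we can perturb $\pi$, as a smooth map, to a Lefschetz fibration with $e$ nodal fibers \cite{Moi}. This fibration and the affine structure of $B_{\bc}$ give two factorizations of the monodromy along $\partial D_b$. Each consists of $e$ conjugates of the monodromy of an $\mathrm I_1$ fiber. By a theorem of Cadavid and V\'elez \cite{CV}, any two such factorizations of the monodromy of a Kodaira fiber of Euler number $e$ are related by Hurwitz moves. So, after composing with a homeomorphism of $B$ supported in the discs, the local system of the Lefschetz fibration is that of $B_{\bc}$, by an isomorphism which is the identity outside the discs. Lemma \ref{lem:bundle}(i) gives $\res\colon M\simeq M(B_{\bc})$.

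Every flat section of $\Lambda_\R$ on $\partial D_b$ extends over $D_b$ minus the nodes. Indeed it is zero in the additive case, and it is a multiple of the common vector $v_i$ in the multiplicative case. By Mayer--Vietoris, a class in $H^1$ with coefficients in $\Lambda_\R$ is determined by its restrictions to the punctured discs and to their complement.

On the complement we know that $\res\lambda=\pm\rad(B_{\bc})$ and $\res\ell=\pm[\phi]$. On a punctured disc all four classes vanish. For $\res\lambda$ and $\res\ell$, the reason is that $H_2(\pi^{-1}(D_b))$ is spanned by holomorphic curves, so that $\Omega$ is exact on $\pi^{-1}(D_b)$. The radiance class vanishes because all the invariant lines pass through the origin, which is then fixed by the affine holonomy. The class $[\phi]$ vanishes because $\phi_b$ is defined on all of $D_b$. Replacing $\res$ by $-\res$ if necessary completes the proof.
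\end{proof}

\section{Finite generation of the potential}\label{sec:finite}

In this section we show that $\phi$ is a convex function of finitely many piecewise affine potentials, of a kind that will give nef line bundles.

\subsection{Admissible potentials}
The classes $\rad(B)$ and $[\phi]$ are rational. So we may fix charts on $B$ with rational transition maps, and local representatives of $\phi$ that differ by rational affine functions. An additive point of $\Sigma$ is the only fixed point of its holonomy, so it is rational. At a multiplicative point the invariant line $x=0$ is rational, but the point itself need not be.

From now on a potential means one of the form $\psi=\phi+f$, with $f$ a continuous function on $B$. Inequalities, maxima and convex combinations of potentials then make sense. Once a representative of $\phi$ is chosen on a subset, potentials are read there as functions. We call $\psi$ \emph{rational piecewise affine} if it is so in the representatives fixed above.

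\begin{lemma}\label{lem:approx}
The potential $\phi$ is a uniform limit of rational piecewise affine potentials that are convex on $B\setminus\Sigma$ and affine near $\Sigma$.
\end{lemma}

\begin{proof}
Let $\eta>0$ be small. For $b\in\Sigma$, let $l_b$ be the constant $\eta$ on $U_b=\{\phi_b\le2\eta\}$, in the representative $\phi_b$. The complement $B'$ of the sets $\{\phi_b<\eta\}$ is compact in $B\setminus\Sigma$. By strict convexity there is $\eta'\in(0,\eta)$ with the following property. Each $a\in B'$ has a compact convex neighborhood $U_a\subset B\setminus\Sigma$ on whose boundary $\phi-l_a\ge\eta'$, where $l_a$ is the tangent of $\phi$ at $a$.

Choose finitely many points $a$ such that the open subsets $\{\phi-l_a<\eta'/4\}$ of $U_a$ cover $B'$. Change each $l_a$ and $l_b$ by an affine function of size less than $\eta'/4$, so that it becomes rational. At each point let $\psi$ be the maximum of those that are defined there. Then $\phi-\eta'/2<\psi<\phi+2\eta$, and none of the functions attains the maximum near the boundary of its domain. So $\psi$ is locally a finite maximum of affine functions. Near $b$ it equals $l_b$.
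\end{proof}

Fix one potential $\psi_0$ as in the lemma, and shrink the discs $D_b$ so that $\psi_0$ is affine on them. On $D_b$ it is constant in the additive case, and a function of $x$ in the multiplicative case. So it is affine on $D_b$ for every placement.

\begin{defi}[Admissible potentials]
A rational piecewise affine potential $\psi$ is \emph{admissible} if there is a placement $\bc$, with rational nodes, such that
\begin{itemize}
\item $\psi$ is convex on $B_{\bc}$ away from the nodes;
\item for $b$ multiplicative, the nodes in $D_b$ are distinct and $\psi$ is affine near each of them;
\item for $b$ additive, all nodes in $D_b$ lie at $b$, and $\psi$ has a local minimum at $b$.
\end{itemize}
\end{defi}

The potentials of Lemma \ref{lem:approx} are admissible. The placement is allowed to depend on $\psi$.

\begin{theorem}\label{thm:finite}
There are finitely many admissible potentials $\psi_1,\dots,\psi_k$ and a function $G\in\mathcal C$ such that $\phi=G(\psi_1,\dots,\psi_k)$.
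\end{theorem}

Say that a function or potential $g$ \emph{supports} $\phi$ at $a$ if $\phi-g$ attains its minimum at $a$. We will find $\psi_1,\dots,\psi_k$ such that, at each point of a dense subset of $B$, some convex combination of them supports $\phi$. The theorem then holds with
\begin{equation}\label{eq:G}
G(y)=\max_{\alpha}\Big(\sum_j\alpha_jy_j+\min_B\big(\phi-\sum_j\alpha_j\psi_j\big)\Big),
\end{equation}
where $\alpha$ runs over the standard simplex. By compactness it is enough to treat a neighborhood of each point $b\in B$. This occupies the rest of the section.

\subsection{Reduction to a local statement}\label{sec:patch}
Let $U$ be a small closed disc around $b$. Let $\phi_b$ be a representative of $\phi$ on $U$ which vanishes at $b$ and is positive elsewhere. For $b\in\Sigma$ we take the one of Section \ref{sec:sing}. Choose $\eta>0$ with $\phi_b>5\eta$ on $\partial U$. By Lemma \ref{lem:approx} there is an admissible $\psi$, convex on $B\setminus\Sigma$ and affine near $\Sigma$, with $\phi-4\eta<\psi<\phi-3\eta$.

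Given a continuous function $g$ on $U$ with $|g|\le\eta$, put $\hat g=\max(g,\psi)$ on $U$ and $\hat g=\psi$ elsewhere. Then $\hat g=\psi$ near $\partial U$, and $\hat g=g$ on the neighborhood $W=U\cap\{\psi<-\eta\}$ of $b$.

\begin{lemma}\label{lem:patch}
Suppose $|g_j|\le\eta$ for all $j$. If a convex combination $\sum\alpha_jg_j$ supports $\phi_b$ at $a$ on $U$, then $\sum\alpha_j\hat g_j$ supports $\phi$ at $a$ on $B$.
\end{lemma}

\begin{proof}
Write $\sum\alpha_jg_j+c\le\phi_b$, with equality at $a$. Evaluating at $b$ gives $c\le\eta$. On $W$ we have $\hat g_j=g_j$. Outside $W$ we have $\hat g_j\le\psi+2\eta$, so $\sum\alpha_j\hat g_j+c\le\psi+3\eta<\phi$. Equality at $a$ persists because $\hat g_j\ge g_j$.
\end{proof}

If $b\notin\Sigma$, take $U$ convex, and take three small rational affine functions $g_j$ whose slopes have $0$ in the interior of their convex hull. The $\hat g_j$ are admissible. For $a$ near $b$, a convex combination of the $g_j$ has slope $d\phi_b(a)$. This settles the regular points.

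If $b$ is additive, it suffices to prove the following for a suitable $U$.
\begin{enumerate}[label=$(\ast)$]
\item There are finitely many nonnegative, homogeneous, rational piecewise linear functions $\Theta_j$, convex off $b$, with this property: for a dense set of points $a$ near $b$, some $\sum\alpha_j\Theta_j$ supports $\phi_b$ at $a$ on $U$, where $\alpha_j\ge0$ and $\alpha_j\to0$ as $a\to b$.
\end{enumerate}
Indeed, we then apply Lemma \ref{lem:patch} to the functions $\beta$ and $\beta+\eps\Theta_j$, where $\eps>0$ is a small rational number and $\beta$ is a small constant that makes them rational.

The supporting inequalities below are proved for $\kappa\phi_b$. Dividing the coefficients by $\kappa$ gives them for $\phi_b$, so we take $\kappa=1$ to lighten the notation.

\subsection{Finite monodromy}
We use the flat cone of angle $\vartheta<2\pi$ and the estimates \eqref{eq:quadratic}. Identify vectors and covectors by the metric, and let $\angle$ be the angular distance. To a covector $\xi$ pointing along a ray of the cone, attach
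\[
\Theta_\xi(z)=|\xi|\,|z|\max\big(0,\cos\angle(z,\xi)\big).
\]
On the universal cover this is the maximum, over the lifts of $\xi$, of the functions equal to $\langle\xi,z\rangle$ within angle $\pi/2$ of $\xi$ and to $0$ elsewhere. So it is convex off $b$, and it is rational piecewise linear if $\xi$ is rational.

Put $\omega=\vartheta/16$ and $q=\cos\omega/\cos(\omega/2)<1$. Choose finitely many rational covectors going around the cone, with consecutive angles at most $\omega/2$. Take for $U$ a round disc on which $\phi_b(z)\ge q|z|^2/2$.

Let $a\ne b$ be close to $b$, and put $\xi=d\phi_b(a)$. Then $\xi=\alpha_1\xi_1+\alpha_2\xi_2$ for two consecutive chosen covectors, with $\alpha_i\ge0$ and $\alpha_1|\xi_1|+\alpha_2|\xi_2|\le|\xi|/\cos(\omega/2)$. Let $g=\alpha_1\Theta_{\xi_1}+\alpha_2\Theta_{\xi_2}$.

The sector of $U$ where $\angle(\cdot,\xi)\le2\omega$ is convex and contains $a$, and $g$ is the linear function $\xi$ on it. So the minimum of $\phi_b-g$ on this sector is attained at $a$. By \eqref{eq:quadratic} it equals $-\frac12|\xi|^2(1+o(1))$. Outside the sector $g(z)\le q|\xi||z|$, so
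\[
\phi_b-g\ \ge\ \tfrac q2|z|^2-q|\xi||z|\ \ge\ -\tfrac q2|\xi|^2 .
\]
Since $q<1$, this proves $(\ast)$.

\subsection{Fibers of type $\mathrm I_n$}\label{sec:In}
We use the square $U$ of Lemma \ref{lem:kodaira}. Let $a$ have height $s=\sigma>0$, and put $\xi=H_x(a)$. Since $H$ is convex in $x$, the minimum
\begin{equation}\label{eq:c}
c=\min_x\big(H(x,\sigma)-\xi x\big)
\end{equation}
is attained at $x(a)$. By \eqref{eq:vertical},
\begin{equation}\label{eq:support}
\xi x+\sigma y+c\le\phi_b\quad\text{on }U,\qquad\text{with equality at }a .
\end{equation}
As $a\to b$, the numbers $\xi$, $\sigma$ and $c$ tend to $0$.

To make room for the nodes we truncate $y$. Choose $r>0$ such that $y+r$ is rational and the segment $I=\{x=0,\ -2r\le y\le0\}$ lies in the interior of $W\cap D_b$. Put $y^r=\max(y,-r)$. On the compact set $U\cap\{y\le-r\}$ the function $\phi_b$ has a positive lower bound. So \eqref{eq:support} still holds with $y^r$ in place of $y$, for $a$ close to $b$.

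Consider four functions $g=\beta+\nu x+\eps y^r$, where $\eps$ is $0$ or a small positive rational number, and $\nu$ takes two small values of opposite signs. Choose these values and the small constants $\beta$ so that each $g$ is rational. For $a$ close to $b$, the function $\xi x+\sigma y^r$ is a convex combination of the four, up to a constant.

Each $\hat g$ is admissible. To see this, place the nodes at distinct rational points of $I$ with $y<-r$. The cuts then lie where $g$ is an affine function of $x$. So near $I$, the function $\hat g=g$ is convex for the new structure, and it is affine near the nodes. Away from $I$ the affine structure on $U$ is unchanged, and $\hat g$ is a maximum of convex functions.

Lemma \ref{lem:patch} now handles the points with $s>0$. Changing the sign of both cycles replaces $u$ by $-u$, and handles the points with $s<0$. For these the nodes are placed on the other side of $b$.

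\subsection{Fibers of type $\mathrm I_n^*$}\label{sec:Instar}
Let $n\ge1$. We work on the square $U$ in the double cover, where $\phi_b$ is $\iota$-invariant and \eqref{eq:c} and \eqref{eq:support} hold. It suffices to treat points $a$ of height $\sigma>0$.

Put $A=n+1$, and shrink $U$ so that $\Im\tau\ge2A$. By \eqref{eq:H} and \eqref{eq:vertical},
\begin{equation}\label{eq:A}
\phi_b\ge H(x,0)\ge Ax^2,\qquad c\le H(0,\sigma)\le-A\sigma^2 .
\end{equation}
The function $\Re\tau-\frac n\pi\arg u$ is bounded, so there is an integer $k_0\ge1$ with $|\Re\tau|\le k_0$ on the upper half of $U$. Also $H(\cdot,0)$ is even, being the minimum of $\phi_b$ on vertical segments. Since $H_{xs}=\Re\tau$, it follows that
\begin{equation}\label{eq:odd}
|H(x,\sigma)-H(-x,\sigma)|\le2k_0\sigma|x| .
\end{equation}

We prove $(\ast)$ with the $\iota$-invariant functions $|x|$ and
\[
\Theta_k=\max(y+kx,\ y\circ\iota-kx),\qquad k\in\Z,\quad|k|\le k_0 .
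\]
They are convex off $b$. By \eqref{eq:iota} we have $\Theta_k=\frac n2|x|+\frac12|h_k|\ge0$, where $h_k=y-y\circ\iota+2kx$. In each case below we find a combination $g\ge\xi x+\sigma y$ with $g+c\le\phi_b$. By \eqref{eq:support}, such a $g$ supports $\phi_b$ at $a$.

\emph{Case 1: $|\xi|\le k_0\sigma$.} Write $(\xi,\sigma)=\alpha(k,1)+\alpha'(k+1,1)$ with $\alpha,\alpha'\ge0$, and put $g=\alpha\Theta_k+\alpha'\Theta_{k+1}$. Where $h_k$ and $h_{k+1}$ have the same sign, $g$ equals $\xi x+\sigma y$ or its transform by $\iota$, and \eqref{eq:support} applies. Elsewhere $|h_k|$ and $|h_{k+1}|$ are at most $2|x|$, so \eqref{eq:A} gives
\[
g\le(\tfrac n2+1)\sigma|x|\le A(x^2+\sigma^2)\le\phi_b-c .
\]

\emph{Case 2: $\xi\ge k_0\sigma$.} Put $g=\sigma\Theta_{k_0}+(\xi-k_0\sigma)|x|$. This is the maximum of $g_1=\sigma y+k_0\sigma x+(\xi-k_0\sigma)|x|$ and $g_1\circ\iota$. Using \eqref{eq:vertical}, \eqref{eq:odd} and \eqref{eq:c} in turn,
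\[
\phi_b-g_1\ \ge\ H(x,\sigma)-k_0\sigma x-(\xi-k_0\sigma)|x|\ \ge\ H(|x|,\sigma)-\xi|x|\ \ge\ c .
\]

The case $\xi\le-k_0\sigma$ is the same, with $\Theta_{-k_0}$. This completes the proof of Theorem \ref{thm:finite}. \qed

\section{The non-archimedean Monge--Amp\`ere equation}

Let $(X,L)$ be a Type III degeneration. After a finite base change its monodromy is unipotent. By \eqref{eq:PL}, the class of $L$ lies in $\delta^\perp$, and its image $\ell\in M$ is orthogonal to $\lambda$. Let $(B,\phi)$, $\psi_0,\dots,\psi_k$ and $G$ be attached to $(M,\lambda,\ell)$ as above. We now turn the $\psi_j$ into metrics on $L$.

\subsection{Adapted models}
Choose a generic placement $\bc$ with rational nodes, and for each $j\ge1$ a placement $\bc_j$ for which $\psi_j$ is admissible. In each $D_b$ choose rational segments, along the invariant line or along the three rays, which contain $b$ and extend beyond all these nodes. Choose a rational triangulation in which the segments are unions of edges, all the nodes are vertices, and every $\psi_j$ is affine on each triangle.

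A base change of order $m$ multiplies $\lambda$, $\kappa$ and $\Omega$ by $m$. It dilates $B$ by $m$ and replaces each potential $\psi$ by $m\psi(\cdot/m)$. After such a base change all triangles are lattice triangles, and subdividing at all lattice points makes them unimodular. Repeating this, we may assume that the triangulation is simplicial and that no two nodes of $\bc$ are adjacent.

\begin{prop}\label{prop:model}
The family $X$ has a generic Kulikov model $\cX$ with dual complex $B_{\bc}$, and $L$ extends to a $\Q$-line bundle $\cL$ on $\cX$ with $\psi_{\cL}=\psi_0$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:lattice}, $M(B_{\bc})$ is unimodular of rank $20$. Let $\cX'$ be a generic Kulikov model with dual complex $B_{\bc}$, with invariants $\delta'$, $M'$ and $\lambda'$. Proposition \ref{prop:lattice} and Lemma \ref{lem:monodromy} give $M\simeq M(B_{\bc})\simeq M'$. The composite is an isometry, because both ends have signature $(2,18)$. It sends $\lambda$ to $\lambda'$ for a suitable choice of the sign of $\delta'$. By Proposition \ref{prop:periods} we can choose $\cX'$ with the same period map as $X$.

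Extend $M\simeq M'$ to an isometry $H^2(X_t,\Z)\simeq H^2(X'_t,\Z)$ sending $\delta$ to $\delta'$. As functionals on $\delta^\perp$, the classes $\Omega_t$ and $\Omega'_t$ differ by an element of $\Hom(M,\Z)=M$, which is locally constant in $t$. After composing with an Eichler transvection they agree on $\delta^\perp$. They then differ by a multiple of $\delta$, which is zero because both are isotropic. We obtain a flat Hodge isometry, and by \eqref{eq:PL} it commutes with the monodromy.

The image $L'$ of $L$ is invariant and of type $(1,1)$, so it comes from a $\Q$-line bundle $\cL$ on $\cX'$. By construction $[\psi_{\cL}]=[\phi]=[\psi_0]$. Hence $\psi_0-\psi_{\cL}$ is represented by a function on $B$ which is affine on triangles, and which we can take rational. After adding a vertical divisor, $\psi_{\cL}=\psi_0$.

By Lemma \ref{lem:nef}, $\cL$ is nef on the central fiber. Since $L'^2>0$, the family $\cX'$ is Moishezon over $\D$, hence dominated by a projective family. So $L'$ is nef on the very general fiber, and by Theorem \ref{thm:SB} on all fibers near $0$. As $L$ is ample, no $(-2)$-class of type $(1,1)$ is orthogonal to $L'$. Thus $L'$ is ample.

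By the Torelli theorem, the Hodge isometry is induced by unique isomorphisms $(X_t,L_t)\simeq(X'_t,L'_t)$. They form a holomorphic section of the scheme of polarized isomorphisms. This scheme is finite over the field of meromorphic germs at $0$, so the section is meromorphic. Hence $\cX=\cX'$ is a model of $X$.
\end{proof}

Let $X^\circ\subset X^{\an}$ be the preimage under $\rho_{\cX}$ of the union of the open triangles.

\begin{prop}\label{prop:FS}
For each $j\ge1$ there is a metric on $L^{\an}$ of the form $\Psi_j=\frac1m\max_i\log|s_{ji}|$, with finitely many sections $s_{ji}$ of $mL$ having no common zero, such that
\[
\Psi_j=\Psi_{\cL}+(\psi_j-\psi_0)\circ\rho_{\cX}\qquad\text{on }X^\circ .
\]
\end{prop}

\begin{proof}
Move the nodes from $\bc$ to $\bc_j$ by the flops of Section \ref{sec:kulikov}, one edge at a time, keeping their order along each segment. Two nodes share a vertex only when they arrive at an additive point, and they then stay there. So every flop starts from a vertex with a single node. We obtain a Kulikov model $\cX_j$ of $X$ with dual complex $B_{\bc_j}$. It is isomorphic to $\cX$ near the triple points, so the two retractions agree on $X^\circ$.

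Since $\psi_0$ is affine on the discs $D_b$, the bundle $\cL$ is numerically trivial on all components involved in the flops. Its transform on $\cX_j$ therefore has the same model metric $\Psi_{\cL}$ and the same potential $\psi_0$. Add to it the vertical divisor defined by $\psi_j-\psi_0$. The result has potential $\psi_j$. It is nef by Lemma \ref{lem:nef}: a minimizing representative exists by convexity at the regular vertices, and by admissibility at the nodes. Theorem \ref{thm:SB} shows that its model metric has the required form.
\end{proof}

\subsection{The solution}
The next theorem contains Theorems \ref{intro:toric}, \ref{intro:comp} and, by \eqref{eq:H}, Theorem \ref{intro:explicit}.

\begin{theorem}\label{thm:main}
With the notation above, and for a suitable choice of the additive constant, the following hold.
\begin{enumerate}
\item $\Psi_{\CY}=G(\Psi_1,\dots,\Psi_k)$ on $X^{\an}$.
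\item $\Psi_{\CY}=\Psi_{\cL}+(\phi-\psi_0)\circ\rho_{\cX}$ on $X^\circ$. So the comparison property holds for $(\cX,\cL)$. It also holds over the maximal faces of $\Sk(X)$ for every snc model dominating $\cX$.
\item There are sections $s_0,\dots,s_N$ of some $mL$, defining a closed embedding, and $F\in\mathcal C$ with $m\Psi_{\CY}=F(\log|s_0|,\dots,\log|s_N|)$. The same is true for every larger finite family of nonzero sections of $mL$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\Psi=G(\Psi_1,\dots,\Psi_k)$. By \eqref{eq:G}, it is a uniform limit of finite maxima of metrics $\sum_j\alpha_j\Psi_j+c$ with rational $\alpha$ and $c$. So it is continuous and semipositive. By Proposition \ref{prop:FS} and Theorem \ref{thm:finite},
\[
\Psi=\Psi_{\cL}+(\phi-\psi_0)\circ\rho_{\cX}\qquad\text{on }X^\circ .
\]
On an open triangle the affine structures of $B$ and $B_{\bc}$ agree, and $\psi_0$ is affine. By Theorem \ref{thm:Vil} and \eqref{eq:MA}, the restriction of $\NAMA(\Psi)$ to $X^\circ$ is $2\kappa^{-2}$ times the area measure of the skeleton.

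There are $\lambda^2$ triangles, each of area $1/2$. So this restriction has mass $\kappa^{-2}\lambda^2=(L^2)$, which is the total mass of the positive measure $\NAMA(\Psi)$. Hence $\NAMA(\Psi)=\mu_0$, and $\Psi=\Psi_{\CY}$ by uniqueness. This proves (1) and the formula in (2).

If an snc model $\cY$ dominates $\cX$, then $\rho_{\cX}\circ\rho_{\cY}=\rho_{\cX}$, and each open $2$-face of $\Sk(\cY)$ contained in $\Sk(X)$ lies in an open triangle of $\cX$. This gives the rest of (2).

For (3), raise the $s_{ji}$ to powers so that $m$ is independent of $j$ and $mL$ is very ample. Substituting in (1) expresses $m\Psi_{\CY}$ as a function $F\in\mathcal C$ of the $\log|s_{ji}|$. Any further section $s$ of $mL$ satisfies $\log|s|-C\le m\Psi_{\CY}$ for some $C$. It can be added to the family by replacing $F(y)$ with $\max(F(y),y'-C)$. In particular we can add enough sections to obtain a closed embedding.
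\end{proof}

\subsection{The polyhedral Monge--Amp\`ere equation}
Let $s_0,\dots,s_N$ and $F$ be as in Theorem \ref{thm:main}(3). Define $\trop=(\log|s_0|,\dots,\log|s_N|)$ where no $s_i$ vanishes, with values in $\R^{N+1}/\R(1,\dots,1)$. This differs by a sign from the convention of \cite{BMP}. The image $\tX$ is a balanced polyhedral space of dimension two. Writing $\bar y$ for the mean of the coordinates, set
\[
\gamma=(\max_iy_i-\bar y)|_{\tX},\qquad \Phi=(F-\bar y)|_{\tX}.
\]
The function $\gamma$ is convex, piecewise affine and positive at infinity. Recall that $\mathrm{PC}^{\mathrm{reg}}(\tX,\gamma)$ consists of the uniform limits of rational piecewise affine, polyhedrally convex functions at bounded distance from $\gamma$.

\begin{theorem}\label{thm:poly}
We have $\Phi\in\mathrm{PC}^{\mathrm{reg}}(\tX,\gamma)$ and $\PMA(\Phi)=m^2\trop_*\mu_0$.
\end{theorem}

\begin{proof}
The function $F$ is a uniform limit of rational piecewise affine functions in $\mathcal C$, and restrictions of convex functions to $\tX$ are polyhedrally convex. This gives the first claim. For the restriction of a semipositive toric metric to a subvariety, the pushforward of the non-archimedean Monge--Amp\`ere measure under $\trop$ is the polyhedral Monge--Amp\`ere measure of the corresponding convex function \cite{Lin}. Hence $\PMA(\Phi)=\trop_*\NAMA(m\Psi_{\CY})=m^2\trop_*\mu_0$.
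\end{proof}

Since $m$ can be replaced by a multiple and sections can be added freely, $\tX$ can be chosen to dominate any given tropicalization by sections of a multiple of $L$. This includes the strongly faithful ones of \cite{APW}.

\subsection{Example}\label{sec:example}
Let $X\subset\PP^3$ be given by $z_0z_1z_2z_3+tP=0$, with $P$ a general quartic, and let $L=\mathcal O(1)$. A small resolution of the $24$ singular points of the total space is a Kulikov model. Its central fiber consists of four planes, with four blowups along each of the six double lines. Thus $\lambda^2=\ell^2=4$ and $\kappa=1$. We identify $S$ by computing the lattice $\{\lambda,\ell\}^\perp\subset M$ from \eqref{eq:numcartier}.

An element of $\widetilde\Lambda$ is given by degrees $a_0,\dots,a_3$ on the planes, and by vectors $b_{ij}\in\Z^4$ for $i<j$ which record the signed multiplicities of the exceptional curves. The coordinates of $b_{ij}$ must sum to $a_i-a_j$. The square is $\sum a_i^2-\sum|b_{ij}|^2$, and orthogonality to $\ell$ means $\sum a_i=0$. In that case the square equals $-\sum|\bar b_{ij}|^2$, where $\bar b_{ij}$ is the projection of $b_{ij}$ to $A_3^*$.

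So $\{\lambda,\ell\}^\perp$ is the negative definite overlattice of $A_3^{\oplus6}$ with glue vectors $(a_i-a_j \bmod 4)_{i<j}$. The glue group is $(\Z/4)^2$. Modulo $4$, and up to permutations and constants, a nonzero glue vector comes from $a=(0,0,2,2)$ or $a=(0,0,1,3)$. Both classes have minimal norm $4$, so the root system is exactly $A_3^{\oplus6}$.

Hence $S$ has six fibers of type $\mathrm I_4$ and Mordell--Weil group $(\Z/4)^2$. Its $j$-map has degree $24$, so $S$ is the elliptic modular surface of level four. The form $\Omega$ corresponds to a cusp form of weight three for $\Gamma(4)$, hence to a multiple of $\eta(\tau)^6$, where $\eta$ is Dedekind's function. The tetrahedron $\Sk(X)$ is therefore identified with the modular curve of level four, and the Calabi--Yau potential is given by
\[
Z=C\int\eta(\tau)^6\,(1,-\tau)\,d\tau,\qquad (x,y)=\Re Z,\qquad d\phi=\det(\Im Z,\,d\Re Z).
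\]
Here $C$ is the constant for which $[\Omega]=\lambda+i\ell$. The Hessian metric is $|C|^2\,\Im\tau\,|\eta(\tau)|^{12}|d\tau|^2$, and its six singular points are the cusps.

\end{document}
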